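\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Blowup for Energy-Critical NLS with Infinite Mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-critical NLS
$$
i\pt_t u=-\Delta u-|u|^{\frac{4}{d-2}}u \quad \mbox{on $\R^d$ with $d\geq 3$}
$$
in its energy space $\dot H^1(\R^d)$, where the mass and the variance may both be infinite. Let $W$ be the ground state. We prove that every radial solution with $E[u_0]<E[W]$ and $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$ blows up in finite time. This removes the $L^2$-hypothesis from the Kenig--Merle dichotomy. For $d\geq 4$, radial symmetry can be replaced by a scale-invariant condition of angular regularity. At the threshold $E[u_0]=E[W]$, we prove a conjecture of Duyckaerts and Merle: their classification of radial solutions holds without finite mass, and the special solution $W^+$ blows up in finite negative time in dimensions $3$ and $4$. The proofs are based on two nonnegative substitutes for the variance.
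\end{abstract}

\maketitle

\section{Introduction and Main Results}

This paper is concerned with singularity formation for the focusing energy-critical nonlinear Schr\"odinger equation
\begin{equation}\label{eq:NLS}
\left\{\begin{aligned}
& i\pt_t u=-\Delta u-|u|^{\alpha}u,\qquad \alpha=\frac{4}{d-2},\\
& u(0)=u_0\in \dot H^1(\R^d),\qquad d\geq 3.
\end{aligned}\right.
\end{equation}
Each datum $u_0$ generates a unique maximal solution on an interval $(T_-,T_+)$; see \cite{CW,TV}. The solution conserves the energy
$$
E[u]=\frac12\int_{\R^d}|\nabla u|^2\,dx-\frac1q\int_{\R^d}|u|^{q}\,dx,\qquad q=\alpha+2=\frac{2d}{d-2}.
$$
Both $E[u]$ and the $\dot H^1$-norm are invariant under the scaling symmetry $u\mapsto\lambda^{-\frac{d-2}{2}}u(t/\lambda^2,x/\lambda)$. We say that $u$ blows up in finite positive time if $T_+<+\infty$. In that case, its norm in $L^{2(d+2)/(d-2)}([0,T_+)\times\R^d)$ is infinite.

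The threshold for the dynamics is set by the {\em ground state}
$$
W(x)=\Big(1+\frac{|x|^2}{d(d-2)}\Big)^{-\frac{d-2}{2}},
$$
which is a static solution of \eqref{eq:NLS} and an optimizer for Sobolev's inequality. Suppose that $E[u_0]<E[W]$. If $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$, then $u$ is global and scatters. This was shown by Kenig--Merle \cite{KM} for radial data in dimensions $3\leq d\leq 5$, and without symmetry by Killip--Visan \cite{KV} for $d\geq5$ and Dodson \cite{Do} for $d=4$. If $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$, then finite-time blowup is proved in \cite{KM,KV} under the additional assumption that
\begin{equation}\label{eq:old}
|x|u_0\in L^2(\R^d)\qquad\mbox{or}\qquad \mbox{$u_0\in L^2(\R^d)$ is radial}.
\end{equation}
These conditions come from the virial arguments of Glassey \cite{Gl} and Ogawa--Tsutsumi \cite{OT}. They are not natural for \eqref{eq:NLS}, since $W$ itself has infinite mass when $d=3,4$. To our knowledge, it has remained open whether they can be dropped, even for radial data.

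Several neighboring problems are better understood. For the energy-critical wave equation, finite speed of propagation makes an $L^2$-assumption unnecessary \cite{KM2}. For NLS with critical Sobolev index $0<s_c<1$, Merle--Rapha\"el \cite{MR} proved blowup for radial data of negative energy in $\dot H^{s_c}\cap\dot H^1$. The recent works \cite{Ya,Pre} remove symmetry and finite variance for the cubic equation in $\R^3$ and for $0<s_c\leq 1/2$, respectively; they concern data of finite mass and energy-subcritical powers. For general powers and finite mass, Du--Wu--Zhang \cite{DWZ} obtained blowup in finite or infinite time.

\subsection{Blowup below the Ground State Energy}
Let $\Lambda=(1-\Delta_{S^{d-1}})^{1/2}$ act on the angular variable. We put $s=1$ if $d\geq5$, and we fix any $s>1$ if $d=4$. For $d\geq 4$, we define
\begin{equation}\label{def:X}
\XX:=\big\{\,a+w\ :\ a,\ \Lambda^s a,\ w\in\dot H^1(\R^d)\ \mbox{ and }\ |x|w\in L^2(\R^d)\,\big\}.
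\end{equation}

\begin{theorem}[Blowup below the Ground State Energy]\label{thm:blowup}
Let $u_0\in\dot H^1(\R^d)$ satisfy
$$
E[u_0]<E[W]\quad\mbox{and}\quad \|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}.
$$
Assume that one of the following holds.
\begin{enumerate}
\item[(i)] $d\geq3$ and $u_0$ is radial.
\item[(ii)] $d\geq4$ and $u_0\in\XX$.
\end{enumerate}
Then the solution of \eqref{eq:NLS} blows up in finite time in both directions, that is, $-\infty<T_-<T_+<+\infty$.
\end{theorem}

\begin{remarks*}
1. Together with \cite{KM,KV}, this gives the full dichotomy in the radial energy space for all $d\geq3$. A radial solution with $E[u_0]<E[W]$ either scatters in both directions or blows up in finite time in both directions.

2. By Sobolev's inequality, both conditions on the size of $u_0$ are satisfied whenever $E[u_0]<0$.

3. For $d\geq5$, the condition on $a$ in \eqref{def:X} says that $a$ and $x\wedge\nabla a$ belong to $\dot H^1$. The class $\XX$ contains both classes in \eqref{eq:old}. It also contains every $u_0\in\dot H^1$ that equals $|x|^{-\beta}g(x/|x|)$ outside a ball, where $g$ is smooth and $\beta>\frac{d-2}{2}$. Such data need not have any symmetry, and their mass is infinite if $g\not\equiv0$ and $\beta\leq\frac d2$.
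\end{remarks*}

\subsection{Blowup at the Threshold}
Let $3\leq d\leq5$. Duyckaerts and Merle \cite{DM} constructed a radial solution $W^+$ with
$$
E[W^+]=E[W],\qquad \|\nabla W^+(t)\|_{L^2}>\|\nabla W\|_{L^2},\qquad \lim_{t\to+\infty}\|W^+(t)-W\|_{\dot H^1}=0 .
$$
They proved that $W^+$ blows up in finite negative time when $d=5$, in which case its mass is finite. They also proved that every other radial solution on this side of the threshold has a bounded lifespan, provided that $u_0\in L^2$. They conjectured that both statements remain true for infinite mass. Our second result confirms this.

\begin{theorem}[Blowup at the Threshold]\label{thm:threshold}
Let $3\leq d\leq5$, and let $u_0\in\dot H^1(\R^d)$ be radial with
$$
E[u_0]=E[W]\quad\mbox{and}\quad \|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}.
$$
\begin{enumerate}
\item[(i)] At least one of $T_-$ and $T_+$ is finite. In particular, $W^+$ blows up in finite negative time.
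\item[(ii)] Both $T_-$ and $T_+$ are finite, unless $u$ coincides with $W^+$ up to phase, scaling, time translation, and time reversal.
\end{enumerate}
\end{theorem}

The restriction $d\leq5$ enters only through two facts quoted from \cite{DM} in Section \ref{sec:threshold}. For the threshold theory in higher dimensions, see \cite{LZ}.

\subsection{Universal Upper Bound on the Kinetic Energy}
Both theorems rest on the following estimate, which holds at every energy level.

\begin{theorem}[Universal Upper Bound]\label{thm:bound}
Let $u$ be the maximal solution of \eqref{eq:NLS} with $u_0\in\dot H^1(\R^d)$.
\begin{enumerate}
\item[(i)] Suppose that $d\geq3$ and $u_0$ is radial. For every $\eps>0$, there is a constant $C(u_0,\eps)$ such that
$$
\int_0^T(T-t)\|\nabla u(t)\|_{L^2}^2\,dt\leq \frac{dE[u_0]+\eps}{2}\,T^2+C(u_0,\eps)\quad\mbox{for $0<T<T_+$}.
$$
\item[(ii)] Suppose that $d\geq4$, $u_0\in\XX$, and $T_+=+\infty$. Then
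$$
\liminf_{T\to+\infty}\frac1T\int_0^T\|\nabla u(t)\|_{L^2}^2\,dt\leq dE[u_0].
$$
\end{enumerate}
In both cases, $T_+=+\infty$ implies that
\begin{equation}\label{ineq:liminf}
\liminf_{t\to+\infty}\|\nabla u(t)\|_{L^2}^2\leq dE[u_0].
\end{equation}
\end{theorem}

\begin{remarks*}
1. The constant $d$ is optimal, because equality holds in \eqref{ineq:liminf} for $u=W$.

2. In particular, no radial solution satisfies $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to+\infty$. For the energy-critical wave equation, the analogue of \eqref{ineq:liminf} is due to Duyckaerts--Kenig--Merle \cite{DKM}.
\end{remarks*}

\subsection{Comments on the Proofs}
For solutions with enough decay, we have
\begin{equation}\label{eq:glassey}
\frac{d^2}{dt^2}\int_{\R^d}\frac{|x|^2}{2}|u|^2\,dx=2\alpha\big(dE[u_0]-\|\nabla u(t)\|_{L^2}^2\big),
\end{equation}
and \eqref{ineq:liminf} follows from the positivity of the variance. To do without \eqref{eq:glassey}, we use substitutes for the variance, as did Boulenger and Lenzmann \cite{BL}, who faced the lack of a variance identity for the biharmonic NLS. They replaced the variance by another nonnegative quantity, the Riesz bivariance. Its time derivative equals the virial plus a nonlinear remainder, which they controlled by radial decay estimates. Our two substitutes are as follows.

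For $d\geq4$, we use the {\em relative variance}
$$
\VV(t)=\frac12\int_{\R^d}|x|^2\,\big|u(t)-e^{it\Delta}z_0\big|^2\,dx ,
$$
where $z_0$ is a far tail of $u_0$. This quantity stays finite, and it obeys a law $\VV'=\MM+\NN$ of the same form as in \cite{BL}. The remainder $\NN$ measures the exchange of mass between the tail and the rest of the solution. We bound it by a Strauss-type inequality. This inequality is applied only to the {\em free} wave $e^{it\Delta}z_0$, which is why $u$ needs no symmetry.

For radial data, and in particular for $d=3$, we use a variance with a nonnegative weight of compact support. As in \cite{MRS,BL}, its radius $R$ depends on the time interval. Its initial value is $o(R^4)$ for every $u_0\in\dot H^1$. Following \cite{MR}, we replace mass conservation by a bound on a scale-invariant local mass. To obtain that bound, we choose $R^4$ proportional to the very quantity $\int_0^T(T-t)\|\nabla u\|_{L^2}^2\,dt$ that we wish to estimate. The initial contribution $o(R^4)$ can then be absorbed. The proof of Theorem \ref{thm:threshold} repeats this device with the excess $\|\nabla u\|_{L^2}^2-\|\nabla W\|_{L^2}^2$. Once a fixed radius has been found, we conclude along the lines of \cite{DM}.

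\subsection{Outlook and Future Problems}
We do not prove Theorem \ref{thm:blowup} for arbitrary non-radial data in $\dot H^1(\R^d)$. Our bound on $\NN$ requires $d\geq4$ and some angular regularity of the tail. It would be interesting to remove either requirement. We also do not know whether $\|\nabla u(t)\|_{L^2}$ must be unbounded near the blowup times in Theorems \ref{thm:blowup} and \ref{thm:threshold}.

\section{Preliminaries and Plan of the Paper}

We write $X\lesssim Y$ if $X\leq CY$, where $C$ depends only on $d$, $s$, and the cutoff functions fixed below. We abbreviate
$$
K[f]=\|\nabla f\|_{L^2}^2,\qquad P[f]=\|f\|_{L^q}^q,\qquad F(f)=|f|^\alpha f .
$$
The definition of the energy gives
\begin{equation}\label{eq:KP}
4(K[f]-P[f])=2\alpha\,(dE[f]-K[f]),\qquad P[f]\lesssim K[f]+|E[f]| .
\end{equation}
Since $K[W]=P[W]$, we have $dE[W]=K[W]$. For a solution $u$, we write $K(t)=K[u(t)]$ and $E=E[u_0]$.

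By the local theory \cite{CW,TV} and the endpoint Strichartz estimate \cite{KT}, solutions of \eqref{eq:NLS} satisfy
\begin{equation}\label{eq:reg}
u\in C(J;\dot H^1)\quad\mbox{and}\quad\nabla u\in L^2(J;L^q)
\end{equation}
on every compact interval $J\subset(T_-,T_+)$. The same holds for free waves with data in $\dot H^1$. The flow preserves radial symmetry, and $\overline{u}(-t)$ is a solution whenever $u(t)$ is.

For $f\in\dot H^1$ and $R>0$, we define the {\bf scaled local mass}
$$
\mu_R[f]:=\sup_{\varrho\geq R}\ \frac{1}{\varrho^2}\int_{|x|\leq\varrho}|f|^2\,dx .
$$
Its square root is a seminorm. Hardy's inequality $\||x|^{-1}f\|_{L^2}\lesssim\|\nabla f\|_{L^2}$ and dominated convergence show that
\begin{equation}\label{eq:mu}
\mu_R[f]\lesssim K[f]\qquad\mbox{and}\qquad \lim_{R\to\infty}\mu_R[f]=0 .
\end{equation}

We fix a radial $\zeta\in C_c^\infty(\R^d)$ with $0\leq\zeta\leq1$ and $\zeta=1$ on the unit ball. With $r=|x|$, we put $\eta(r)=\min\{(r-1)_+^2,1\}$. In Appendix \ref{sec:cutoff}, we construct a radial $\phi\in C_c^4(\R^d)$ such that
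\begin{equation}\label{eq:phi}
\left\{\begin{aligned}
&\phi=r^2/2\ \mbox{ for $r\leq1$},\qquad 0\leq\phi\leq r^2/2,\qquad |\nabla\phi|^2\lesssim\phi,\\
&1-\phi''\geq\eta^2/2,\qquad |d-\Delta\phi|\lesssim\eta^2 .
\end{aligned}\right.
\end{equation}
For $\psi\in\{\phi,\zeta\}$, we set $\psi_R(x)=R^2\psi(x/R)$.

Section \ref{sec:virial} contains the localized virial estimates, and Section \ref{sec:relative} treats the relative variance. Theorems \ref{thm:bound}, \ref{thm:blowup}, and \ref{thm:threshold} are then proved in Sections \ref{sec:bound}, \ref{sec:blowup}, and \ref{sec:threshold}, in this order.

\section{Localized Virial Identity}\label{sec:virial}

For real $\psi\in C_c^4(\R^d)$ and $f\in\dot H^1$, we define
$$
\VV_\psi[f]:=\int\psi|f|^2,\qquad \MM_\psi[f]:=2\Im\int\overline f\,\nabla\psi\cdot\nabla f,
$$
$$
\QQ_\psi[f]:=4\sum_{j,k}\int(\pt_{j}\pt_k\psi)\,\pt_j\overline f\,\pt_kf-\int(\Delta^2\psi)|f|^2-\frac4d\int(\Delta\psi)|f|^q .
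$$
Let $\psi\in\{\phi,\zeta\}$. From the compact support of $\psi$, the Cauchy--Schwarz inequality, and \eqref{eq:mu}, we obtain
\begin{equation}\label{ineq:basic}
\begin{gathered}
0\leq\VV_{\psi_R}[f]\lesssim R^4\mu_R[f],\qquad |\MM_{\psi_R}[f]|\lesssim R^2\sqrt{\mu_R[f]K[f]},\\
|\QQ_{\psi_R}[f]|\lesssim K[f]+P[f].
\end{gathered}
\end{equation}
In the other direction, we have
\begin{equation}\label{ineq:muV}
\mu_R[f]\leq\sup_{\varrho\geq R}\varrho^{-4}\,\VV_{\zeta_\varrho}[f].
\end{equation}
We shall need the standard virial identities in the presence of a forcing term.

\begin{lemma}[Time Evolution of $\VV_\psi$ and $\MM_\psi$]\label{lem:virial}
Let $v$ have the regularity \eqref{eq:reg} on a compact interval $J$. Suppose that $i\pt_tv=-\Delta v-F(v)-h$ with $h\in C(J;L^{q'})$. Then $\VV_\psi[v]$ and $\MM_\psi[v]$ are absolutely continuous, and
\begin{align}
\frac{d}{dt}\VV_\psi[v]&=\MM_\psi[v]-2\Im\int\psi\,\overline v\,h,\label{eq:V}\\
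\frac{d}{dt}\MM_\psi[v]&=\QQ_\psi[v]-2\Re\int\overline h\,\big(2\nabla\psi\cdot\nabla v+(\Delta\psi)v\big).\label{eq:M}
\end{align}
\end{lemma}

\begin{proof}
Put $G=F(v)+h\in C(J;L^{q'})$. For a smooth solution of $i\pt_tv=-\Delta v-G$, integration by parts gives \eqref{eq:V} and \eqref{eq:M} with $G$ in place of $h$ and with the last term of $\QQ_\psi$ omitted. We apply this to spatial mollifications of $v$ and $G$. The mollifications converge in $C(J;\dot H^1)$ and $C(J;L^{q'})$, respectively, and those of $\nabla v$ converge in $L^2(J;L^q)$. Hence the time-integrated identities pass to the limit.

It remains to compute the contribution of $F(v)$. We have $\Im(\overline vF(v))=0$ and $\Re(\overline{F(v)}\nabla v)=\frac1q\nabla|v|^q$. Since $1-\frac2q=\frac2d$, it follows that
$$
-2\Re\int\overline{F(v)}\big(2\nabla\psi\cdot\nabla v+(\Delta\psi)v\big)=-\frac4d\int(\Delta\psi)|v|^q .
$$
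This is the omitted term.
\end{proof}

If $f$ is radial, then \eqref{eq:KP} allows us to write
\begin{equation}\label{eq:QR}
\QQ_{\phi_R}[f]=2\alpha\,(dE[f]-K[f])+\RR_R[f],
\end{equation}
where
$$
\RR_R[f]:=-4\int(1-\phi_R'')|\pt_rf|^2+\frac4d\int(d-\Delta\phi_R)|f|^q-\int(\Delta^2\phi_R)|f|^2 .
$$
All three integrands vanish for $|x|\leq R$. The next lemma is a scale-invariant form of the estimate of Ogawa and Tsutsumi. Its constants do not depend on $K[f]$.

\begin{lemma}[Bound for $\RR_R$]\label{lem:R}
There are constants $\eps_0,C_0>0$ such that, for all radial $f\in\dot H^1$ and all $R>0$ and $0<\eps\leq\eps_0$,
$$
\mu_R[f]\leq\eps\quad\mbox{implies}\quad \RR_R[f]\leq C_0\eps .
$$
\end{lemma}

\begin{proof}
By scaling, we may take $R=1$. For $j\geq0$, let $A_j=\{2^j\leq|x|\leq2^{j+1}\}$ and
$$
B_j=\int_{A_j}\frac{|f|^2}{|x|^2},\qquad D_j=\int_{A_j}\eta^2|\pt_rf|^2,\qquad D=\sum_{j\geq0}D_j .
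$$
The hypothesis gives $B_j\lesssim\eps$. Since $\eta=1$ for $r\geq2$, Hardy's inequality for $\eta f$ yields
\begin{equation}\label{ineq:B}
\sum_{j\geq0}B_j\lesssim\|\nabla(\eta f)\|_{L^2}^2+B_0\lesssim D+\eps .
\end{equation}

Set $y(r)=r^{d-2}|f(r)|^2$. Using $|\eta'|\lesssim 1/r$ and the Cauchy--Schwarz inequality, we find
$$
\sup_{A_j}\,\eta y\leq\int_{2^j}^{2^{j+1}}\big(2^{-j}\eta y+|(\eta y)'|\big)\,dr\lesssim B_j+\sqrt{B_jD_j}.
$$
Now $|f|^q=r^{-2}|f|^2y^{\alpha/2}$. Since $0<\alpha/2\leq2$, we also have $y^{\alpha/2}\leq\eps^{\alpha/2}(1+\eps^{-2}y^2)$. Therefore
$$
\int_{A_j}\eta^2|f|^q\lesssim\eps^{\alpha/2}\Big(B_j+\eps^{-2}B_j^2(B_j+D_j)\Big)\lesssim\eps^{\alpha/2}(B_j+D_j).
$$
We sum over $j$ and use \eqref{ineq:B} and \eqref{eq:phi}. The term with $\Delta^2\phi$ is $O(\eps)$, and so
$$
\RR_1[f]\leq-2D+C\eps^{\alpha/2}(D+\eps)+C\eps .
$$
The lemma follows once $\eps_0\leq1$ satisfies $C\eps_0^{\alpha/2}\leq2$.
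\end{proof}

\section{Relative Variance and Estimates}\label{sec:relative}

In this section, we assume that $d\geq4$. We set $p=\frac{2d}{d-4}$ for $d\geq5$ and $p=\infty$ for $d=4$, so that $\frac1p+\frac2d=\frac12$. We begin with a variant of the Strauss inequality; see \cite{CO} for related estimates with angular regularity.

\begin{lemma}[Weighted Sobolev Inequality]\label{lem:strauss}
If $g$ and $\Lambda^sg$ belong to $\dot H^1$, then
$$
\big\||x|g\big\|_{L^p}+\|\nabla g\|_{L^2}\lesssim\|\nabla\Lambda^sg\|_{L^2}.
$$
\end{lemma}

\begin{proof}
Define $Z(\tau,\omega)=e^{\frac{d-2}{2}\tau}g(e^\tau\omega)$ on $\R\times S^{d-1}$. Then $\||x|g\|_{L^p}=\|Z\|_{L^p}$ and
$$
\|\nabla g\|_{L^2}^2=\iint\Big(|\pt_\tau Z|^2+|\nabla_\omega Z|^2+\tfrac{(d-2)^2}{4}|Z|^2\Big)\,d\tau\,d\omega .
$$
Thus $\|\nabla\Lambda^sg\|_{L^2}$ is comparable to $\|\pt_\tau\Lambda^sZ\|_{L^2}+\|\Lambda^{s+1}Z\|_{L^2}$. Since $\Lambda\geq1$, this controls $\|\nabla g\|_{L^2}$.

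Let $d\geq5$, so that $s=1$. We apply in turn Sobolev's inequality on $S^{d-1}$, Minkowski's inequality, and Sobolev's inequality on $\R$. This gives
$$
\|Z\|_{L^p}\lesssim\big\|\Lambda^{2-\frac2d}Z\big\|_{L^p_\tau L^2_\omega}\leq\big\|\Lambda^{2-\frac2d}Z\big\|_{L^2_\omega L^p_\tau}\lesssim\big\||\pt_\tau|^{\frac2d}\Lambda^{2-\frac2d}Z\big\|_{L^2}.
$$
The operators $|\pt_\tau|$ and $\Lambda$ commute, and $\xi^{2/d}\ell^{2-2/d}\leq(\xi+\ell)\ell$ for $\xi,\ell\geq0$. The claim follows.

For $d=4$, we have $s+\frac12>\frac32$, and hence
$$
\|Z\|_{L^\infty}^2\lesssim\sup_\tau\big\|\Lambda^{s+\frac12}Z(\tau)\big\|_{L^2_\omega}^2\leq2\,\|\pt_\tau\Lambda^sZ\|_{L^2}\|\Lambda^{s+1}Z\|_{L^2}. \qedhere
$$
\end{proof}

Let $u_0=a+w\in\XX$ and $0<\eps\leq1$. We set $z_0=(1-\zeta(x/\varrho))a$. Radial multipliers commute with $\Lambda$, so Hardy's inequality shows that $\|\nabla\Lambda^sz_0\|_{L^2}\to0$ as $\varrho\to\infty$. The free flow commutes with $\Lambda$ and preserves the $\dot H^1$-norm. By Lemma \ref{lem:strauss}, we can therefore fix $\varrho$ so large that $z(t)=e^{it\Delta}z_0$ satisfies
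\begin{equation}\label{ineq:z}
\big\||x|z(t)\big\|_{L^p}+\|\nabla z(t)\|_{L^2}\leq\eps\quad\mbox{for all $t\in\R$}.
\end{equation}
Let $v=u-z$. Then $v(0)=w+\zeta(x/\varrho)a$, and thus $|x|v(0)\in L^2$. We define the {\bf relative variance} and the associated virial by
$$
\VV(t):=\frac12\int|x|^2|v(t)|^2,\qquad \MM(t):=2\Im\int\overline{v}(t)\,x\cdot\nabla v(t).
$$

\begin{lemma}[Time Evolution of $\VV$]\label{lem:relative}
Let $k(t)=1+|E|+K(t)$. The functions $\VV$ and $\MM$ are finite and locally absolutely continuous on $[0,T_+)$. For almost every $t$, we have
\begin{align}
&\VV'(t)=\MM(t)+\NN(t)\quad\mbox{with}\quad|\NN(t)|\leq C_1\eps\sqrt{\VV(t)k(t)},\label{eq:relV}\\
&\MM'(t)\leq2\alpha\,(dE-K(t))+C_1\eps\,k(t),\label{eq:relM}
\end{align}
where $C_1$ depends only on $d$.
\end{lemma}

\begin{proof}
{\bf Step 1 (The Forcing Term).} The function $v$ solves
$$
i\pt_tv=-\Delta v-F(v)-h\quad\mbox{with}\quad h=F(u)-F(u-z).
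$$
We have $|h|\lesssim|z|(|u|+|z|)^\alpha$ and $\alpha d/2=q$. By H\"older's inequality, \eqref{eq:KP}, and \eqref{ineq:z},
\begin{equation}\label{ineq:h}
\big\||x|h\big\|_{L^2}\lesssim\big\||x|z\big\|_{L^p}\big(P[u]+P[z]\big)^{2/d}\lesssim\eps\,k^{2/d}\leq\eps\sqrt k .
\end{equation}
The last step uses $d\geq4$ and $k\geq1$. We also note that $\|\nabla v\|_{L^2}\lesssim\sqrt k$.

\medskip
{\bf Step 2 (Finiteness).} By \eqref{eq:phi}, we have $|\nabla\phi_R|^2\lesssim\phi_R\leq|x|^2/2$ uniformly in $R$. Hence \eqref{eq:V} and \eqref{ineq:h} imply
$$
\Big|\frac{d}{dt}\VV_{\phi_R}[v]\Big|\lesssim\sqrt{\VV_{\phi_R}[v]}\,\Big(\|\nabla v\|_{L^2}+\big\||x|h\big\|_{L^2}\Big)\lesssim\sqrt{k\,\VV_{\phi_R}[v]} .
$$
It follows that $\VV_{\phi_R}[v(t)]^{1/2}\leq\VV(0)^{1/2}+C\int_0^t\sqrt k$. By Fatou's lemma, $\VV$ is bounded on compact subintervals of $[0,T_+)$.

\medskip
{\bf Step 3 (Conclusion).} We let $R\to\infty$ in the time-integrated forms of \eqref{eq:V} and \eqref{eq:M} with $\psi=\phi_R$. Dominated convergence applies, because
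$$
|\nabla\phi_R|\lesssim|x|,\qquad|\nabla^2\phi_R|\lesssim1,\qquad|\Delta^2\phi_R|\lesssim|x|^{-2}\mathbf 1_{\{|x|\geq R\}} .
$$
We obtain $\VV'=\MM+\NN$ with $\NN=-\Im\int|x|^2\overline vh$, as well as
$$
\MM'=4\,(K[v]-P[v])-2\Re\int\overline h\,(2x\cdot\nabla v+d\,v).
$$
Now \eqref{eq:relV} follows from \eqref{ineq:h}. By \eqref{ineq:h} and Hardy's inequality, the last integral is $O(\eps k)$. Finally, \eqref{ineq:z} and Sobolev's inequality give
$$
|K[v]-K[u]|+|P[v]-P[u]|\lesssim\eps\big(1+K[u]^{\frac12}+P[u]^{\frac{q-1}{q}}\big)\lesssim\eps k .
$$
In view of \eqref{eq:KP}, this proves \eqref{eq:relM}.
\end{proof}

\section{Universal Upper Bound on the Kinetic Energy}\label{sec:bound}

\subsection{Proof of Theorem \ref{thm:bound} (i)}
Let $A\geq1$ be a large parameter. By \eqref{eq:mu}, there is $R_0=R_0(u_0,A)$ with
\begin{equation}\label{def:R0}
\mu_{R_0}[u_0]+\sqrt{\mu_{R_0}[u_0]K[u_0]}\leq A^{-2}.
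\end{equation}
We fix $T\in(0,T_+)$ and define the finite numbers
$$
I=\int_0^T(T-t)K(t)\,dt,\qquad I_*=I+(1+|E|)T^2,\qquad R=\big(R_0^4+AI_*\big)^{1/4}.
$$
Note that $R\geq R_0$ and $R^2\geq T$.

\medskip
{\bf Step 1 (Control of the Local Mass).} Let $\varrho\geq R$ and $0\leq t\leq T$. Lemma \ref{lem:virial} with $h=0$ yields
$$
\VV_{\zeta_\varrho}[u(t)]=\VV_{\zeta_\varrho}[u_0]+t\,\MM_{\zeta_\varrho}[u_0]+\int_0^t(t-\tau)\,\QQ_{\zeta_\varrho}[u(\tau)]\,d\tau .
$$
By \eqref{ineq:basic}, \eqref{def:R0}, and \eqref{eq:KP}, we get
$$
\VV_{\zeta_\varrho}[u(t)]\lesssim A^{-2}(\varrho^4+T\varrho^2)+I_*\lesssim A^{-1}\varrho^4 .
$$
From \eqref{ineq:muV}, we deduce that $\mu_R[u(t)]\lesssim A^{-1}$ on $[0,T]$. If $A$ exceeds a constant depending only on $d$, then Lemma \ref{lem:R} applies and gives
$$
\RR_R[u(t)]\leq CA^{-1}\quad\mbox{for $0\leq t\leq T$}.
$$

\medskip
{\bf Step 2 (Conclusion).} We now expand $\VV_{\phi_R}[u(T)]$ in the same way. Using \eqref{eq:QR} and $\phi\geq0$, we find
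$$
0\leq\VV_{\phi_R}[u(T)]\leq CA^{-2}R^4+\alpha\,dE\,T^2-2\alpha I+CA^{-1}T^2 .
$$
Since $A^{-2}R^4\leq R_0^4+A^{-1}I_*$, this implies
$$
\Big(2\alpha-\frac CA\Big)I\leq\Big(\alpha\,dE+\frac{C(1+|E|)}{A}\Big)T^2+CR_0^4 .
$$
Here $C$ depends only on $d$, and $R_0$ does not depend on $T$. We obtain assertion (i) by taking $A$ large in terms of $d$, $E$, and $\eps$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{thm:bound} (ii)}
Suppose that the assertion fails. Then $\int_0^t(K-dE)\geq c_0t$ for some $c_0>0$ and all large $t$. Consider
$$
Y(t):=\int_0^tk(\tau)\,d\tau=\int_0^t(K(\tau)-dE)\,d\tau+(1+|E|+dE)\,t .
$$
We have $Y(t)\geq t$, and there is $c>0$ such that
\begin{equation}\label{ineq:c}
2\alpha\int_0^t(K(\tau)-dE)\,d\tau\geq4c\,Y(t)\quad\mbox{for all large $t$}.
\end{equation}
The constant $c$ depends only on $u$. We choose $0<\eps\leq1$ with $C_1\eps\leq c$ and $C_1^2\eps^2\leq4c$, and we construct $\VV$ and $\MM$ for this $\eps$.

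Integrating \eqref{eq:relM} and using \eqref{ineq:c}, we get
$$
\MM(t)\leq\MM(0)-3c\,Y(t)\leq-2c\,Y(t)\quad\mbox{for all large $t$}.
$$
Put $\xi=\sqrt{\VV k}/Y$. Since $Y'=k$, we infer from \eqref{eq:relV} that
$$
\frac{d}{dt}\Big(\frac{\VV}{Y}\Big)=\frac{\MM+\NN}{Y}-\xi^2\leq-2c+C_1\eps\,\xi-\xi^2\leq-2c+\frac{C_1^2\eps^2}{4}\leq-c
$$
for almost all large $t$. Hence $\VV/Y$ eventually becomes negative, which is impossible.

This proves (ii). If $T_+=+\infty$, then each of (i) and (ii) bounds a time average of $K$, and \eqref{ineq:liminf} follows. \hfill$\blacksquare$

\section{Existence of Blowup below the Ground State Energy}\label{sec:blowup}

We now prove Theorem \ref{thm:blowup}. Suppose that $K(t_1)=K[W]$ at some time $t_1$. The sharp Sobolev inequality \cite{Au,Ta} gives $P[u(t_1)]\leq P[W]$, and so $E\geq E[W]$, contrary to our assumption. By continuity, we conclude that
$$
K(t)>K[W]=dE[W]>dE\quad\mbox{for all $t\in(T_-,T_+)$}.
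$$
This is incompatible with \eqref{ineq:liminf}. Hence $T_+<+\infty$. The datum $\overline{u}_0$ satisfies the same hypotheses, and time reversal shows that $T_->-\infty$. \hfill$\blacksquare$

\section{Existence of Blowup at the Threshold}\label{sec:threshold}

Let $3\leq d\leq5$, and let $u$ be as in Theorem \ref{thm:threshold}. We write
$$
\delta(t):=K(t)-K[W],\qquad W_{\theta,\lambda}(x):=e^{i\theta}\lambda^{-\frac{d-2}{2}}W(x/\lambda).
$$
If $\delta(t_1)=0$, then $u(t_1)$ is a radial optimizer for Sobolev's inequality with the same norm as $W$. It then equals some $W_{\theta,\lambda}$ by \cite{Au,Ta}, so that $u$ is static. This contradicts $\delta(0)>0$. Therefore $\delta(t)>0$ for all $t$, and \eqref{eq:QR} reads
\begin{equation}\label{eq:Qdelta}
\QQ_{\phi_R}[u(t)]=-2\alpha\,\delta(t)+\RR_R[u(t)].
\end{equation}

We use two results from \cite[Sections 3 and 6]{DM} on radial solutions with energy $E[W]$.

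\smallskip
{\bf (M) Modulation.} There is $\delta_0>0$ with the following property. On every time interval where $0<\delta(t)<\delta_0$, there are real $C^1$-functions $\theta$, $\lambda>0$, and $b$ such that
$$
\|u(t)-W_{\theta(t),\lambda(t)}\|_{\dot H^1}\lesssim\delta,\qquad \delta\lesssim|b|\lesssim\delta,\qquad|b'|+|\theta'|+\frac{|\lambda'|}{\lambda}\lesssim\frac{\delta}{\lambda^2}.
$$

{\bf (U) Uniqueness.} Suppose that $T_+=+\infty$ and $\delta>0$, and that $\|u(t)-W\|_{\dot H^1}\leq Ce^{-ct}$ for some $c,C>0$ and all large $t$. Then $u$ is a time translate of $W^+$.

\smallskip
Neither statement assumes finite mass.

\begin{lemma}[Virial Bounds at the Threshold]\label{lem:thr}
There is a constant $\eps_1>0$ such that the following holds for all $R>0$ and $t\in(T_-,T_+)$.
\begin{enumerate}
\item[(i)] $|\MM_{\psi_R}[u(t)]|\lesssim R^2\delta(t)$ for $\psi\in\{\phi,\zeta\}$.
\item[(ii)] If $\mu_R[u(t)]\leq\eps_1$, then $\QQ_{\phi_R}[u(t)]\leq-\alpha\,\delta(t)$.
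\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:mu} and \eqref{ineq:basic}, the quadratic form $R^{-2}\MM_{\psi_R}$ is bounded on $\dot H^1$ uniformly in $R$. It vanishes at every $W_{\theta,\lambda}$. Thus (i) follows from (M) when $\delta<\delta_0$, and from $K\lesssim\delta$ when $\delta\geq\delta_0$.

By \eqref{eq:Qdelta}, part (ii) amounts to showing $\RR_R[u]\leq\alpha\delta$. Let $0<\delta_1<\min\{\delta_0,1\}$ and $\eps_1\leq\delta_1^2$. Suppose first that $\delta\leq\delta_1$, and let $\widetilde W=W_{\theta,\lambda}$ be given by (M). Taking $\varrho=\max\{R,\lambda\}$ in the definition of $\mu_R$, we see that
$$
\min\{1,\lambda/R\}\lesssim\mu_R[\widetilde W]^{1/2}\leq\mu_R[u]^{1/2}+\mu_R[u-\widetilde W]^{1/2}\lesssim\delta_1 .
$$
Hence $\lambda/R\lesssim\delta_1$ if $\delta_1$ is small. By scaling, the exterior norm
$$
\gamma:=\|\nabla\widetilde W\|_{L^2(|x|\geq R)}+\big\||x|^{-1}\widetilde W\big\|_{L^2(|x|\geq R)}+\|\widetilde W\|_{L^q(|x|\geq R)}
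$$
depends only on $\lambda/R$, and it tends to zero with this ratio. Since $\widetilde W$ is a static solution with $K[\widetilde W]=dE[\widetilde W]$, Lemma \ref{lem:virial} and \eqref{eq:QR} give $\RR_R[\widetilde W]=0$. The integrands in $\RR_R$ are supported in $\{|x|\geq R\}$, and $q>2$. Therefore
$$
|\RR_R[u]|=\big|\RR_R[u]-\RR_R[\widetilde W]\big|\lesssim(\gamma+\delta)\,\delta .
$$
We fix $\delta_1$ so small that this yields $|\RR_R[u]|\leq\alpha\delta$.

Finally, we decrease $\eps_1$ so that $\eps_1\leq\eps_0$ and $C_0\eps_1\leq\alpha\delta_1$. Lemma \ref{lem:R} then covers the case $\delta>\delta_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threshold}}
We proceed in three steps.

\medskip
{\bf Step 1 (Integral Bound).} Fix $t_0\in(T_-,T_+)$. Let $t_1\leq t_0\leq t_2$ lie in the lifespan, and put $S=\int_{t_1}^{t_2}\delta(t)\,dt$. We integrate \eqref{eq:V} with $\psi=\zeta_\varrho$ from $t_0$. By Lemma \ref{lem:thr} (i), \eqref{ineq:basic}, and \eqref{ineq:muV},
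$$
\mu_R[u(t)]\lesssim\mu_R[u(t_0)]+R^{-2}S\quad\mbox{for $t\in[t_1,t_2]$ and $R>0$}.
$$
In view of \eqref{eq:mu}, there are $R_0=R_0(u(t_0))$ and $C_2=C_2(d)$ such that
\begin{equation}\label{eq:goodR}
\mu_R[u(t)]\leq\eps_1\ \mbox{ on $[t_1,t_2]$}\quad\mbox{whenever}\quad R^2\geq R_0^2+C_2S .
\end{equation}
We take $R^2=R_0^2+C_2S$. Then Lemma \ref{lem:thr} gives
$$
\alpha S\leq\MM_{\phi_R}[u(t_1)]-\MM_{\phi_R}[u(t_2)]\lesssim(R_0^2+S)\big(\delta(t_1)+\delta(t_2)\big).
$$
Consequently, there is $c_*>0$, depending only on $d$, such that
\begin{equation}\label{ineq:S}
\int_{t_1}^{t_2}\delta(t)\,dt\lesssim R_0^2\big(\delta(t_1)+\delta(t_2)\big)\quad\mbox{if $\delta(t_1)\leq c_*$ and $\delta(t_2)\leq c_*$}.
\end{equation}

\medskip
{\bf Step 2 (Proof of (i)).} Suppose that $u$ is defined on all of $\R$. Since $dE=K[W]$, estimate \eqref{ineq:liminf} and time reversal provide sequences $t_n^\pm\to\pm\infty$ with $\delta(t_n^\pm)\to0$. We apply \eqref{ineq:S} on $[t_n^-,t_n^+]$ with $t_0=0$ and let $n\to\infty$. This gives $\int_\R\delta(t)\,dt=0$, which contradicts $\delta>0$.

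\medskip
{\bf Step 3 (Proof of (ii)).} After a time reversal, we may assume that $T_+=+\infty$. In this step, the constants $c$ and $C$ may depend on $u$.

By \eqref{ineq:liminf}, there is a sequence $\tau_n\to+\infty$ with $\delta(\tau_n)\to0$. We choose $t_0=t_1$ with $\delta(t_0)\leq c_*$ and apply \eqref{ineq:S} with $t_2=\tau_n$. This shows that $\int_{t_0}^\infty\delta<\infty$. By \eqref{eq:goodR}, there is a single radius $R$ with $\mu_R[u(t)]\leq\eps_1$ for all $t\geq t_0$. Integrating Lemma \ref{lem:thr} (ii) over $[t,\tau_n]$ and letting $n\to\infty$, we obtain
\begin{equation}\label{ineq:exp}
0<\alpha\int_t^\infty\delta(\tau)\,d\tau\leq\MM_{\phi_R}[u(t)]\leq C\delta(t)\quad\mbox{for $t\geq t_0$}.
\end{equation}
Gronwall's lemma now yields $\int_t^\infty\delta\leq Ce^{-ct}$.

By \eqref{ineq:exp}, the nonnegative function $\VV_{\phi_R}[u(t)]$ is strictly increasing. It is therefore bounded below by a positive constant for $t\geq t_0+1$. On the other hand, $W_{\theta,\lambda}$ tends to zero weakly in $\dot H^1$ as $\lambda\to0$ or $\lambda\to\infty$, and so $\VV_{\phi_R}[W_{\theta,\lambda}]\to0$ by Rellich's theorem. Since $\VV_{\phi_R}^{1/2}$ is Lipschitz on $\dot H^1$, there is $0<\delta_2<\delta_0$ such that $\lambda(t)$ lies in a fixed compact subset of $(0,\infty)$ whenever $t\geq t_0+1$ and $\delta(t)\leq\delta_2$. At such times, (M) gives
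\begin{equation}\label{ineq:mod}
|b'|+|\theta'|+|\lambda'|\leq C\delta .
\end{equation}

As long as $\delta\leq\delta_2$ on $[\tau_n,t]$, it follows that
$$
\delta(t)\leq C|b(t)|\leq C\Big(\delta(\tau_n)+\int_{\tau_n}^\infty\delta\Big).
$$
For large $n$, the right side is less than $\delta_2/2$. By continuity, \eqref{ineq:mod} then holds for all $t\geq\tau_n$. Hence $b$, $\theta$, and $\lambda$ converge exponentially fast to limits $b_\infty$, $\theta_\infty$, and $\lambda_\infty>0$. Moreover, $b_\infty=0$ because $\delta(\tau_n)\to0$. We conclude that
$$
\|u(t)-W_{\theta_\infty,\lambda_\infty}\|_{\dot H^1}\leq Ce^{-ct}\quad\mbox{for all large $t$}.
$$
After a change of phase and scale, (U) identifies $u$ with a time translate of $W^+$. \hfill$\blacksquare$

\appendix

\section{Construction of the Cutoff Function}\label{sec:cutoff}

Let $g(r)=r-\frac15(r-1)_+^5$. Then $g\geq0$ on $[0,\frac52]$ and $g'\leq0$ on $[2,\frac52]$. Choose a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[\frac52,\infty)$, and set
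$$
\Phi(r)=\int_0^rg(\varrho)\chi(\varrho)\,d\varrho .
$$
The function $\Phi$ is nonnegative, concave for $r\geq2$, and constant for $r\geq\frac52$. We define $\phi(r)=\Phi(r)\zeta(r/\ell)$, where $\ell\geq3$ is so large that $\phi''\leq\frac12$ for $r\geq2$.

For $r\leq2$, we have
$$
1-\phi''=\eta^2\qquad\mbox{and}\qquad d-\Delta\phi=\eta^2+\frac{d-1}{5r}(r-1)_+^5 .
$$
For $r\geq2$, we have $\eta=1$. This gives the second line of \eqref{eq:phi}. Integrating $\phi''\leq1$ twice shows that $\phi\leq r^2/2$. Finally, the bound $|\nabla\phi|^2\leq2\|\nabla^2\phi\|_{L^\infty}\phi$ holds for every nonnegative function in $C_c^2(\R^d)$.

\end{document}
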